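\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{alg}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\tv}{d_{\rm TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sos}{\preceq_{\rm sos}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Finding outliers among $G$ Gaussian clusters\\ takes $p^{G+1}$ observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outliers can hide clusters, and clusters can hide outliers. An arbitrary $G$-component Gaussian mixture in $p$ dimensions can be fitted in polynomial time despite a constant proportion of outliers, but the sample size this requires has been known only as $p^{\Theta(G)}$. The exponent is shown to be $G+1$. A polynomial-time trimming algorithm is given that fits the mixture from $O(p^{G+1})$ observations. It needs no separation, no constraint on the mixing proportions or covariance matrices, and no knowledge of the number of outliers. Conversely, when $n\le p^{G+1-\gamma}$ for any fixed $\gamma>0$, efficient statistical query algorithms and low-degree polynomials cannot tell well-separated clusters with an arbitrarily small fixed proportion of gross outliers from a single clean Gaussian. The same threshold governs the problem of counting gross outliers.
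\end{abstract}

\section{Introduction}
Model-based clustering treats each cluster as a sample from one component of a finite mixture. The usual choice is the Gaussian mixture on $\R^p$,
\begin{equation}\label{eq:mix}
F=\sum_{g=1}^G\pi_g N(\mu_g,\Sigma_g),
\end{equation}
where the mixing proportions $\pi_g\ge0$ sum to one and the matrices $\Sigma_g$ are positive definite. Real data also contain outliers. A point is outlying only in relation to the clusters, yet a few outliers can ruin the estimate of those clusters. One would like a procedure that is feasible to run, is not told the number of outliers, and leaves the covariance matrices unconstrained. This is the aim of the OCLUST algorithm of Clark and McNicholas (2019), whose justification assumes that the clusters are well separated and contain many observations.

How many observations does such a procedure need? Fix $G$ and let $p$ grow. If computing time is ignored, about $p^2$ observations suffice (Ashtiani et al., 2020). For polynomial time, the known upper and lower bounds are $p^{O(G)}$ and $p^{\Omega(G)}$, with different constants in the exponents. We show that the answer is $p^{G+1}$. Theorem~\ref{thm:upper} gives the algorithm, for all mixtures of the form \eqref{eq:mix}. Theorem~\ref{thm:lower} gives matching lower bounds in the statistical query and low-degree models. Corollary~\ref{cor:count} identifies the gross outliers exactly.

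The exponent has a simple explanation. Along one direction, $G$ clusters can imitate a single Gaussian in their first $2G-1$ moments, but not in their first $2G$. A tiny proportion of distant outliers can extend the imitation by two more moments. It can go no further: if the data are trimmed until the moment of order $2G+2$ is bounded, the remaining outliers cannot disturb the lower moments. That bound can be verified from $p^{G+1}$ observations.

The difficulty lies in turning this into an algorithm. Moments of order at most $2G$ do not determine a mixture with $G\ge2$ components, even on the line. Moreover, at this sample size the empirical moment tensors are accurate along each direction but not in Frobenius norm, which is what earlier methods use. We therefore use the moments only to locate the few directions in which the mixture is not Gaussian. Outside these directions, the differences between the covariance matrices behave like differences of location, and they can be found by principal components.

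\section{Related Work}
\subsection{Outliers in Gaussian Model-Based Clustering}
Outliers may be absorbed by a uniform component (Banfield and Raftery, 1993) or by contaminated Gaussian components (Punzo and McNicholas, 2016). They may instead be trimmed. TCLUST (Garc\'ia-Escudero et al., 2008) trims a given proportion under an eigenvalue constraint, and OCLUST trims until the leave-one-out log-likelihoods agree with a beta mixture. These methods do not come with polynomial-time guarantees against arbitrary outliers.

Moitra and Valiant (2010) fit arbitrary Gaussian mixtures in polynomial time when there are no outliers. Outliers were handled for one Gaussian by Diakonikolas et al.\ (2016), for two equally weighted components by Kane (2021), and for any fixed $G$ by Liu and Moitra (2021), under side conditions, and by Bakshi et al.\ (2022), without them. Liu and Moitra (2022) improve the dependence of the error on the proportion of outliers. The closest result to ours is that of Bakshi et al., which uses $p^{O(G)}$ observations. Their algorithm estimates Hermite tensors of order up to $4G$ in Frobenius norm, a mean estimation problem in dimension of order $p^{4G}$.

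Several ideas are borrowed. The recursion that separates very different or very thin components, and the extraction of a subspace from flattened Hermite tensors, come from the papers just cited. Trimming by down-weighting goes back to Diakonikolas et al.\ (2016), and the use of sum-of-squares moment bounds to Hopkins and Li (2018) and Kothari et al.\ (2018). The Gaussian rounding in Lemma~\ref{lem:sample} follows Depersin and Lecu\'e (2022). The algorithm of Bakshi et al.\ is called as a subroutine, in a dimension that does not depend on $p$. The new part of the upper bound is the reduction in Section~\ref{sec:reduce}.

\subsection{General Limits on Efficient Estimation}
Diakonikolas et al.\ (2017) showed that a hidden direction is hard to detect if the distribution along it matches many Gaussian moments. When the first unmatched moment has order $m$, the threshold is $p^{m/2}$; see Mao and Wein (2021) and Dudeja and Hsu (2024). The ``parallel pancakes'' of Diakonikolas et al.\ match $2G-1$ moments, which gives $p^G$. Buhai and Steurer (2023) observe that outliers can play the role of the lightest pancakes when there are many components. For $G=1$, outliers are known to raise the cost of estimating a covariance matrix in operator norm from $p$ to $p^2$ (Diakonikolas et al., 2017, 2025). Our lower bound applies this standard machinery to a construction with $G$ clusters and $2G+1$ matched moments.

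\section{Methodology}
\subsection{A Sufficient Sample Size}
Throughout, $c$ and $C$ denote positive constants that depend only on $G$ and may change from line to line. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ is the Frobenius norm, and $\Pi_W$ is orthogonal projection onto $W$. Expectations under $F$ and under its $g$th component are written $\E$ and $\E_g$.

\begin{assumption}\label{ass:model}
The observations $x_1,\dots,x_n$ are independent draws from a distribution $P$ with $\tv(P,F)\le\eps$, where $F$ is as in \eqref{eq:mix}.
\end{assumption}

This covers $P=(1-\eps)F+\eps Q$ for any distribution $Q$ of outliers.

\begin{theorem}\label{thm:upper}
For each $G\ge1$ there is an algorithm, running in time polynomial in $n$ and $p$, with the following property. Under Assumption~\ref{ass:model}, and without being given $\eps$, it returns a Gaussian mixture $\hat F$ with at most $G$ components such that, with probability at least $0.99$,
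\[
\tv(\hat F,F)\le C\Big(\eps+\frac{p^{G+1}}{n}\Big)^{c}.
\]
\end{theorem}

The proof is completed in Section~\ref{sec:alg}. It uses three published results.
\begin{itemize}
\item[(F1)] (Arbas et al., 2023.) Put $\Delta=\|\Sigma^{-1/2}(\hat\mu-\mu)\|+\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F$. The total variation distance between $N(\mu,\Sigma)$ and $N(\hat\mu,\hat\Sigma)$ lies between $c\min(1,\Delta)$ and $C\Delta$.
\item[(F2)] (Devroye and Lugosi, 2001, Ch.~6.) Given $N$ Gaussian mixtures $F_j$ and $m$ observations from $P$, the minimum distance estimate selects, with probability at least $0.9999$, one within total variation $3\min_j\tv(F_j,P)+C\sqrt{\log(2N)/m}$ of $P$. It runs in polynomial time if the probabilities it needs are found by simulation.
\item[(F3)] (Bakshi et al., 2022, parameter recovery theorem.) Under Assumption~\ref{ass:model} in dimension $d$, with $\eps$ given, an algorithm using $(2d/\eps)^C$ observations and time returns a mixture with $G_1\le G$ components. With probability at least $0.9$, there is a partition $R_0,\dots,R_{G_1}$ of the true components such that $R_0$ has total weight at most $C\eps^c$ and, for each $i\ge1$, the $i$th fitted component is within $C\eps^c$ in total variation of every member of $R_i$, and its weight is within $C\eps^c$ of their total weight.
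\end{itemize}

Until Section~\ref{sec:alg}, we take $\eps$ as known and make a second, temporary, assumption.

\begin{assumption}\label{ass:temp}
We have $\eps=a^K$, $\pi_g\ge a$ for all $g$, and $n=\lceil C\eps^{-8}p^{G+1}\rceil$. Here $a$ is sufficiently small and $K$ is sufficiently large, both in terms of $G$.
\end{assumption}

The constant $K$ is chosen last, and the constants in the lemmas do not depend on it. Thus any quantity $a^{-C}\eps^c$ is smaller than any fixed power of $a$ that appears below.

\subsection{Trimming}
For weights $w\in[0,1]^n$, write $\hE_wh=n^{-1}\sum_iw_ih(x_i)$, and let $\delta(w)=n^{-1}\sum_i(1-w_i)$ be the proportion trimmed. Let $\mathcal P$ be the space of polynomials on $\R^p$ of degree at most $G+1$.

\begin{lemma}\label{lem:sample}
With probability at least $0.98$, the following both hold.
\begin{itemize}
\item[(a)] There are weights $u$ with $\delta(u)\le3\eps$ such that $\hE_uq^2\le(1+\eps)\E q^2$ for all $q\in\mathcal P$.
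\item[(b)] If $\kappa\ge\eps$ and $\delta(w)\le\kappa$, then $\hE_wq^2\ge(1-C\sqrt{\kappa/a})\E q^2$ for all $q\in\mathcal P$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:sample}. We work on this event, which is unaffected by affine changes of coordinates. It concerns all polynomials at once, so it applies to those chosen using the data. The weights $u$ are unknown to the algorithm.

Given scores $s_i\ge0$ with $\sum_iw_is_i>0$, a \emph{trimming step} replaces each positive $w_i$ by $w_i(1-s_i/s_{\max})$, where $s_{\max}=\max\{s_i:w_i>0\}$. At least one observation is removed completely, so there can be at most $n$ steps.

\begin{lemma}\label{lem:trim}
Start with all $w_i=1$. If every step satisfies $\sum_iu_iw_is_i\le(1-\kappa)\sum_iw_is_i$, then $\delta(w)\le3\eps/\kappa$ throughout.
\end{lemma}
\begin{proof}
The amounts $D_i$ removed in a step satisfy $\kappa\sum_iD_i\le\sum_i(1-u_i)D_i$. Summing over the steps gives $\kappa\sum_i(1-w_i)\le\sum_i(1-u_i)(1-w_i)\le3\eps n$.
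\end{proof}

Put $y=(1,x')'$ and $M=\E yy'$. For homogeneous polynomials in $v\in\R^{p+1}$, write $f_1\sos f_2$ if $f_2-f_1$ is a sum of squares of polynomials. This relation is expressible by a semidefinite program. For $1\le j\le G+1$,
\begin{equation}\label{eq:sos}
\hE_u(v'y)^{2j}\ \sos\ 2\,\E(v'y)^{2j}\ \sos\ Ca^{-j}(v'Mv)^j.
\end{equation}
For the first relation, the difference is a quadratic form in $v^{\otimes j}$ whose matrix is positive semidefinite by Lemma~\ref{lem:sample}(a). For the second, $\E_g(v'y)^{2j}$ is a positive combination of products of $j$ factors, each equal to $(\E_gv'y)^2$ or $\Var_g(v'y)$. Each factor is a nonnegative quadratic form bounded by $v'Mv/a$, and the factors can be replaced one at a time.

\begin{lemma}\label{lem:white}
One can compute affine coordinates in which $\|M-I\|\le\eps^{1/3}$.
\end{lemma}

The proof is in Appendix~\ref{app:white}. The next lemma is a trimmed version of principal components analysis, and it will be used twice.

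\begin{lemma}\label{lem:span}
Let $z$ be a known polynomial map of degree at most two from $\R^p$ to a Euclidean space. Suppose that $\lambda_-I\preceq\sum_g\pi_g\Cov_g(z)\preceq\lambda_+I$, with $\lambda_+>0$ known. One can compute a subspace $W$ of dimension at most $G$ such that, for all $g$,
\[
\dist(\E_gz,W)^2\le(\lambda_+-\lambda_-+4\eps^{1/4}\lambda_+)/a.
\]
\end{lemma}
\begin{proof}
We may assume that the space has dimension greater than $G$. Put $\rho=\eps^{1/4}$ and start with all $w_i=1$. Let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $\hE_wzz'$, with eigenvectors $e_j$. If $\nu_{G+1}\le(1+\rho)\lambda_+$, stop and return the span $W$ of $e_1,\dots,e_G$. Otherwise put $\bar z=(e_j'z/\sqrt{\nu_j})_{j\le G+1}$, trim with scores $s_i=\|\bar z(x_i)\|^2$, and repeat.

We have $\hE_w\bar z\bar z'=I_{G+1}$. Let $N\preceq I_{G+1}$ be the same average taken with weights $u_iw_i$. Some unit vector $f\in\R^{G+1}$ is orthogonal to all $G$ vectors $\E_g\bar z$. By Lemma~\ref{lem:sample}(a),
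\[
f'Nf\le(1+\eps)\E(f'\bar z)^2\le(1+\eps)\lambda_+/\nu_{G+1}\le1-\rho/4.
\]
Hence $\tr N\le G+1-\rho/4$, and Lemma~\ref{lem:trim} applies with $\kappa=\rho/(4G+4)$. So $\delta(w)\le C\eps^{3/4}$ at termination. For any unit vector $e\perp W$, Lemma~\ref{lem:sample}(b) now gives
\[
(1+\rho)\lambda_+\ge\hE_w(e'z)^2\ge(1-\rho/2)\Big\{\lambda_-+\sum_g\pi_g(e'\E_gz)^2\Big\},
\]
and the result follows.
\end{proof}

\begin{definition}[Split]
A set $S\subset\R^p$ is a \emph{split} if the components can be divided into two nonempty groups, those in the first giving $S$ probability at least $1-a^2$ and those in the second giving it probability at most $a^2$.
\end{definition}

A split reduces the problem to two problems with fewer components. Put $R=a^{-4}$ and $B_g=\Sigma_g-I$. We either find a split or reach coordinates in which
\begin{equation}\label{eq:bounded}
\|M-I\|\le3\eps^{1/3},\qquad\|\mu_g\|\le R,\qquad\|B_g\|_F\le R\quad\text{for all }g.
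\end{equation}

\begin{lemma}\label{lem:split}
From $10G$ further observations, one can compute $10G^2$ sets and $10G$ affine coordinate systems such that, with probability at least $0.99$, one of the sets is a split or \eqref{eq:bounded} holds in one of the systems.
\end{lemma}
\begin{proof}
Use the coordinates of Lemma~\ref{lem:white}. Take $z(x)=xx'$ and $m_g=\E_gz=\Sigma_g+\mu_g\mu_g'$, so that $m_g\preceq(2/a)I$. For symmetric $A$,
\begin{equation}\label{eq:var}
\Var_g(x'Ax)=2\tr(A\Sigma_gA\Sigma_g)+4\mu_g'A\Sigma_gA\mu_g,
\end{equation}
which is at most $24a^{-2}\|A\|_F^2$. Put $t=a^{-3}$. Lemma~\ref{lem:span} gives $W$ with $\dist(m_g,W)\le t$. By Chebyshev's inequality, $\|\Pi_W(z-m_g)\|_F\le t$ with probability at least $1-a^2$ under component $g$. Label the components so that $\pi_1\ge1/G$. With probability at least $0.99$, one of the further observations, $x_0$ say, satisfies $\|\Pi_W(z(x_0)-m_1)\|_F\le t$. The constructions below are carried out for each of them.

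Let $d_g=\|\Pi_W(m_g-m_1)\|_F$. Suppose that some $d_g$ exceeds $6Gt$. Then one of the intervals $(6jt,6jt+6t]$, $0\le j<G$, contains no $d_g$. For that $j$, the triangle inequality shows that
\[
\{x:\|\Pi_W(z(x)-z(x_0))\|_F\le(6j+3)t\}
\]
is a split.

Otherwise $\Pi_Wz(x_0)$ is within $Ct$ of every $m_g$, and hence of $\E xx'$. Let $\Gamma$ be its projection, in Frobenius norm, onto the convex set $\{\Gamma:\|\Gamma-I\|\le\eps^{1/3}\}$. This set contains $\E xx'$, so $\|\Gamma-m_g\|_F\le Ct$ for all $g$. Because $\|\mu_g\|^2\le2/a$, the change $x\mapsto\Gamma^{-1/2}x$ gives \eqref{eq:bounded}.
\end{proof}

\subsection{Reduction of the Dimension}\label{sec:reduce}
For real numbers $\alpha_g$ and $\beta_g$, define $h_m(\alpha,\beta)$ by
\[
\sum_{g=1}^G\pi_g\exp(\alpha_gs+\beta_gs^2/2)=\sum_{m\ge0}h_m(\alpha,\beta)\frac{s^m}{m!}.
\]
When all $\beta_g>-1$, this is the mean of the $m$th Hermite polynomial under $\sum_g\pi_gN(\alpha_g,1+\beta_g)$. The first $2G$ of these numbers reveal any departure from $N(0,1)$.

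\begin{lemma}\label{lem:uni}
There is $C_0=C_0(G)$ such that, for $0<\theta<1$, if $|h_m(\alpha,\beta)|\le a^{C_0}\theta^{2G}$ for $1\le m\le2G$, then $|\alpha_g|\le\theta$ and $|\beta_g|\le\theta^2$ for all $g$.
\end{lemma}

The proof is in Appendix~\ref{app:uni}. We fix the following powers of $a$:
\[
\lambda=a^{12G+13},\quad\zeta=a\lambda,\quad\omega=a^{10}\zeta^2,\quad\theta=a^{10}\omega^2,\quad\tau=a^{C_0}\theta^{2G}/2.
\]

\begin{lemma}\label{lem:U}
Suppose that \eqref{eq:bounded} holds. One can compute a subspace $U\subset\R^p$ of dimension at most $a^{-C}$ such that $\|\Pi_{U^\perp}\mu_g\|\le\omega$ and $\|B_g\Pi_{U^\perp}\|\le\omega$ for all $g$.
\end{lemma}
\begin{proof}
Let $T_m$ be the symmetric tensor for which $T_m(b,\dots,b)$ equals $h_m$ evaluated at $\alpha_g=b'\mu_g$ and $\beta_g=b'B_gb$. It is a combination of symmetrized products of the $\mu_g$ and $B_g$, so $\|T_m\|_F\le R_1:=CR^{2G}$ for $m\le2G$. For symmetric tensors $S=(S_1,\dots,S_{2G})$, with $S_0=1$, and for $v=(t,b')'$, put
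\[
\Phi_S(v)=\sum_{m=0}^{2G}\binom{2G}{m}S_m(b,\dots,b)\,\mathrm E(t+\|b\|Z)^{2G-m},\qquad Z\sim N(0,1).
\]
This is a homogeneous polynomial of degree $2G$ in $v$, and it is affine in $S$. Comparing moment generating functions shows that $\Phi_T(v)=\E(v'y)^{2G}$.

Put $\Lambda=Ca^{-G-1}$ and $\xi=\eps^{1/(2G+2)}$. Solve the semidefinite program that asks for $w\in[0,1]^n$ and $S$ such that
\begin{itemize}
\item[(i)] $\delta(w)\le3\eps$, and $\|S_m\|_F\le R_1$ for all $m$;
\item[(ii)] $\hE_w(v'y)^{2G+2}\sos\Lambda\|v\|^{2G+2}$;
\item[(iii)] $\pm\{\hE_w(v'y)^{2G}-\Phi_S(v)\}\sos\xi\|v\|^{2G}$.
\end{itemize}
The pair $(u,T)$ is feasible. Indeed, (ii) follows from \eqref{eq:sos}. Both parts of Lemma~\ref{lem:sample}, read as matrix inequalities for $y^{\otimes G}$, give $\pm\{\hE_u(v'y)^{2G}-\Phi_T\}\sos C\sqrt{\eps/a}\,\Phi_T$. Since $\Phi_T\sos\Lambda\|v\|^{2G}$, this gives (iii).

Now let $(w,S)$ be any solution, and let $\|v\|=1$. Write $w_i=u_iw_i+(1-u_i)w_i$. Lemma~\ref{lem:sample}, H\"older's inequality and (ii) give
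\[
(1-C\sqrt{\eps/a})\Phi_T(v)\le\hE_w(v'y)^{2G}\le(1+\eps)\Phi_T(v)+(3\eps)^{1/(G+1)}\Lambda^{G/(G+1)}.
\]
Therefore $|\Phi_S-\Phi_T|\le3\xi$ on the unit sphere. Fix a unit vector $b$ and let $t$ range over $[-1,1]$. The polynomials $\mathrm E(t+Z)^j$, $j\le2G$, are linearly independent, so $|(S_m-T_m)(b,\dots,b)|\le C\xi$ for every $m$. By polarization, $|(S_m-T_m)(b_1,\dots,b_m)|\le C\xi\le\tau$ for all unit vectors $b_1,\dots,b_m$.

Regard each $S_m$ as a $p\times p^{m-1}$ matrix. Let $U$ be spanned by all left singular vectors of these matrices with singular value above $\tau$. By (i), $\dim U\le2GR_1^2/\tau^2$. For unit vectors $b\perp U$ and $b_2,\dots,b_m\in\R^p$,
\begin{equation}\label{eq:small}
|T_m(b,b_2,\dots,b_m)|\le2\tau,\qquad1\le m\le2G.
\end{equation}
Lemma~\ref{lem:uni} gives $|b'\mu_g|\le\theta$ and $|b'B_gb|\le\theta^2$ for all $g$, which proves the first claim.

It remains to bound $e'B_gb$ for an arbitrary unit vector $e$. If $G=1$, then $T_2(b,e)=e'B_1b+(e'\mu_1)(b'\mu_1)$, so $|e'B_1b|\le2\tau+R\theta\le\omega$. If $G\ge2$, use the identity
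\begin{multline*}
T_4(b,b,e,e)=\sum_g\pi_g\Big[2(e'B_gb)^2+4(e'\mu_g)(b'\mu_g)(e'B_gb)\\
+\{(b'\mu_g)^2+b'B_gb\}\{(e'\mu_g)^2+e'B_ge\}\Big].
\end{multline*}
The second and third terms in the bracket are at most $CR^2\theta$ in absolute value. By \eqref{eq:small}, $(e'B_gb)^2\le CR^2\theta/a\le\omega^2$.
\end{proof}

Outside $U$, the matrices $B_g$ are small in operator norm. They may still be large in Frobenius norm, which is the norm that matters in (F1). The next lemma recovers this remaining part.

\begin{lemma}\label{lem:list}
Suppose that \eqref{eq:bounded} holds. From $\eps^{-C}$ further observations, one can compute a list of at most $a^{-C}$ pairs $(\hat\mu,\hat\Sigma)$ such that, with probability at least $0.9$, for each $g$ some pair satisfies $\|\hat\mu-\mu_g\|+\|\hat\Sigma-\Sigma_g\|_F\le\zeta$.
\end{lemma}
\begin{proof}
Take $U$ from Lemma~\ref{lem:U}, and let $V$ be the space of symmetric matrices $A$ with $\Pi_UA\Pi_U=0$. Write $B_g=B_g^0+B_g^1$, where $B_g^0=\Pi_UB_g\Pi_U$ and $B_g^1=\Pi_VB_g$. Then $\|B_g^1\|\le2\omega$.

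Project the further observations onto $U$, add independent standard Gaussian noise in $U$ to keep the problem well conditioned, and apply (F3). No component lies in $R_0$, because $a>C\eps^c$. By (F1), and after subtracting the known covariance, we obtain at most $G$ pairs that include an estimate of each $(\Pi_U\mu_g,B_g^0)$ with error at most $CR\eps^c\le\zeta/4$.

For $B_g^1$, take $z(x)=\Pi_V(xx'-I)$. Let $A\in V$ with $\|A\|_F=1$. Substituting $\Sigma_g=I+B_g$ in \eqref{eq:var} gives
\[
\sum_g\pi_g\Var_g(x'Ax)=2+4\tr\{A^2(\E xx'-I)\}+\sum_g\pi_g\{2\tr(AB_gAB_g)+4\mu_g'AB_gA\mu_g\}.
\]
The second term is at most $12\eps^{1/3}$ in absolute value. Because $\Pi_UA\Pi_U=0$, we have $\tr(AB_g^0AB_g^0)=0$ and $\|\Pi_UA\mu_g\|\le\omega$. Every other contribution to the last sum contains $B_g^1$. Hence the right-hand side is within $CR^2\omega$ of $2$.

Lemma~\ref{lem:span} now gives a subspace $W\subset V$, of dimension at most $G$, with
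\[
\dist(\E_gz,W)^2\le C(R^2\omega+\eps^{1/4})/a\le(\zeta/8)^2.
\]
Also $\E_gz=B_g^1+\Pi_V(\mu_g\mu_g')$, and $\|\Pi_V(\mu_g\mu_g')\|_F\le2R\omega\le\zeta/8$. So $B_g^1$ is within $\zeta/4$ of the ball of radius $R$ in $W$. Take a $\zeta/4$-net of that ball with at most $(CR/\zeta)^G$ points. For every pair $(\hat\mu,\hat B^0)$ found above and every net point $A$, list $(\hat\mu,I+\hat B^0+A)$. The total error is at most $3\zeta/4+\omega\le\zeta$.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}
The procedure $\mathcal A_G(\eps)$ below takes $\eps$ as an input and is defined by recursion on $G$. It does not know which of its candidates is good, and it leaves that choice to (F2). A branch is abandoned if one of its computations fails or exceeds its allowance of time or observations.

\begin{alg}[$\mathcal A_G(\eps)$, with $a=\eps^{1/K}$]\leavevmode
\begin{enumerate}
\item If $G>1$, take the output of $\mathcal A_{G-1}(2a)$ as a candidate.
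\item Draw the sample of Assumption~\ref{ass:temp}. Compute the sets and coordinate systems of Lemma~\ref{lem:split}, and compute the list of Lemma~\ref{lem:list} in each system.
\item For each list, take as candidates all mixtures of $G$ listed pairs with positive definite $\hat\Sigma$ and with proportions on a grid of mesh at most $a$.
\item For each listed pair, let $b$ be a unit eigenvector for the smallest eigenvalue of $\hat\Sigma$. Form the sets $\{x:|b'(x-\hat\mu)|\le a^{6j+3}\}$, $1\le j\le G$.
\item For each set $S$ from Steps 2 and 4 and each $1\le k<G$, run $\mathcal A_k(2a)$ on new observations falling in $S$, and run $\mathcal A_{G-k}(2a)$ on new observations falling outside $S$. Take as candidates the mixtures of the two outputs, with proportions on the grid.
\item Repeat Steps 1--5 twenty times on new observations. Express all candidates in the original coordinates, and select one by (F2) using $\lceil a^{-3}\rceil$ new observations.
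\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first show, by induction on $G$, that $\mathcal A_G(\eps)$ uses $C\eps^{-C}p^{G+1}$ observations and polynomial time, and has error at most $C\eps^c$ with probability at least $0.999$. We may assume that $\eps$ is small. There are $a^{-C}$ candidates and recursive calls. Each call is allowed to draw $C/a$ times the number of observations it must accept. This gives the bounds on observations and time. By (F2), it suffices to show that one pass of Steps 1--5 produces, with probability at least $1/2$, a candidate within $Ca^c$ of $F$.

If some $\pi_g<a$, then $P$ is within $2a$ of a mixture with $G-1$ components, and Step 1 succeeds. So suppose that Assumption~\ref{ass:temp} holds, together with the events of Lemmas~\ref{lem:sample}, \ref{lem:split} and, where it applies, \ref{lem:list}. These have joint probability at least $0.87$.

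Suppose that Step 5 is given a split $S$. Let $F_1$ be the normalized mixture of its first group, and let $\pi\ge a$ be the weight of that group. The restriction of $P$ to $S$ differs from $\pi F_1$ by at most $2\eps+a^2$ in $L^1$ norm. Hence $P(S)\ge a/2$ and $\tv(P(\cdot\mid S),F_1)\le2a$. The same holds for the complement of $S$ and the second group. When $k$ is the size of the first group, the induction hypothesis shows that Step 5 produces a candidate within $Ca^c$ of $F$, with probability at least $0.9$.

If Step 2 finds no split, then \eqref{eq:bounded} holds in one of the coordinate systems, and we work in that system. If $\Sigma_g\succeq\lambda I$ for all $g$, then by (F1) each component is within $C\zeta/\lambda=Ca$ of a listed Gaussian. Step 3 then succeeds.

Otherwise some component, say the first, has an eigenvalue below $\lambda$. Take its listed approximation $(\hat\mu,\hat\Sigma)$ and the vector $b$ of Step 4, and put $r_g^2=\E_g\{b'(x-\hat\mu)\}^2$. Then $r_1^2\le\lambda+2\zeta+\zeta^2\le a^{12G+12}$. On the other hand, $\sum_g\pi_gr_g^2\ge\Var(b'x)\ge1/2$, so some $r_g^2\ge1/2$. One of the intervals $(a^{6j+6},a^{6j})$, $1\le j\le G$, contains no $r_g$. Consider the corresponding set in Step 4. If $r_g\le a^{6j+6}$, component $g$ gives it probability at least $1-a^6$, by Markov's inequality. If $r_g\ge a^{6j}$, component $g$ gives it probability at most $Ca^3\le a^2$, because every Gaussian variable $Y$ satisfies $\Pr\{|Y|\le t(\mathrm EY^2)^{1/2}\}\le Ct$. The set is therefore a split. This completes the induction. When $G=1$, the cases that need a recursive call cannot occur.

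Finally, suppose that $\eps$ is unknown. Run $\mathcal A_G(2^{-j})$ on the first half of the data, for every $j$ for which there are enough observations. Select among the outputs by (F2), using the second half. Unless the claimed bound is trivial, one of these values satisfies $\eps\le2^{-j}\le C\{\eps+(p^{G+1}/n)^c\}$, and the theorem follows.
\end{proof}

\begin{rmk}[The cost of outliers]
Polynomials of degree $G+1$ are needed only for constraint (ii). Suppose that $P=F$ and $G\ge2$. Once $n\ge\eps^{-C}p^G\log^C(2p)$, Gaussian hypercontractivity and the inequality of Rudelson (1999) give Lemma~\ref{lem:sample} for degree $G$ with all $u_i=1$. One may then fix $w=u$ and omit (ii). The recursive calls involve at most $G-1$ components, so the exponent falls to $G$. The last factor of $p$ is thus due to the outliers.
\end{rmk}

\subsection{Computational Complexity}
We count real arithmetic at unit cost, and we treat eigendecompositions and semidefinite programs as polynomial-time operations. The constraints in the programs can be relaxed by a factor of two without affecting the proofs, so approximate solutions suffice. The programs have size $p^{O(G)}\eps^{-C}$.

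We now show that the exponent cannot be lowered in two standard models of efficient computation. The first is that of Feldman et al.\ (2017). An algorithm submits functions $\varphi:\R^p\to[0,1]$ to an oracle $\mathrm{VSTAT}(n)$. If $\varphi$ has mean $t$, the oracle may return any value within $\max\{1/n,\sqrt{t(1-t)/n}\}$ of $t$, which is the accuracy of $n$ observations. The second model consists of the polynomials of low degree in the whole sample.

\begin{theorem}\label{thm:lower}
For each $G\ge1$ there are $\eps_0,c_0>0$ such that, for every $\eps\in(0,\eps_0]$, there is $B=B(G,\eps)$ with the following property. For every $p\ge2$ there are distributions $P_b=(1-\eps)F_b+\eps Q_b$, indexed by unit vectors $b\in\R^p$, such that the following hold.
\begin{itemize}
\item[(a)] $F_b$ and $Q_b$ are Gaussian mixtures with $G$ and two components, all sharing one covariance matrix. The proportions in $F_b$ are at least $c_0$. Any two of the $G+2$ means are at Mahalanobis distance at least $c_0p$, and $\tv(F_b,N(0,I))\to1$ as $p\to\infty$.
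\item[(b)] An algorithm that uses $\mathrm{VSTAT}(n)$ to distinguish $N(0,I)$ from every $P_b$, with probability at least $2/3$, makes at least
\[
\frac{1}{48B^2np^2}\exp\Big\{\frac{p}{2(8B^2n)^{1/(G+1)}}\Big\}
\]
queries.
\item[(c)] Let $f(x_1,\dots,x_n)$ be a polynomial of degree at most $D\le p/4$ with mean $0$ and variance $1$ under $N(0,I)$. Its mean $\bar f$ under $P_b$, averaged over uniform $b$, satisfies
\[
\bar f^{\,2}\le\exp\{2B^2n(D/p)^{G+1}\}-1.
\]
\end{itemize}
\end{theorem}

Thus superpolynomially many queries are needed when $n=o\{(p/\log p)^{G+1}\}$, and polynomials of bounded degree fail when $n=o(p^{G+1})$. By (a), an estimator with total variation error at most $1/3$ would distinguish these cases.

\begin{proof}
Let $J$ be the symmetric tridiagonal matrix, indexed by $0,\dots,G+1$, with zero diagonal and off-diagonal entries $\sqrt1,\dots,\sqrt G,\vartheta$. Let $\nu$ be its spectral measure at the first coordinate vector, so that the $m$th moment of $\nu$ is $(J^m)_{00}$. It has exactly $G+2$ atoms. The moments of $N(0,1)$ are given by the same formula for the infinite matrix with off-diagonal entries $\sqrt1,\sqrt2,\dots$. A closed walk from $0$ needs $2G+2$ steps to use the entry $\vartheta$. Hence $\nu$ and $N(0,1)$ share their first $2G+1$ moments.

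Deleting $\vartheta$ leaves a matrix of norm at most $2\sqrt G$, and the deleted part has eigenvalues $\pm\vartheta$ and $0$. By Weyl's inequality, $G$ atoms lie in $[-2\sqrt G,2\sqrt G]$ and the other two lie within $2\sqrt G$ of $\pm\vartheta$. The moment of order $2G$ is fixed, so the outer atoms contribute $O(\vartheta^{m-2G})$ to the $m$th moment for $0\le m<2G$. Their total mass is positive, is continuous in $\vartheta$ for large $\vartheta$, and tends to zero. It therefore takes every sufficiently small value $\eps$. Any limit of the inner part as $\vartheta\to\infty$ has at most $G$ atoms and matches $2G-1$ Gaussian moments, so it is the Gauss--Hermite rule. The inner weights and gaps are thus bounded below in terms of $G$.

Put $\sigma=1/p$. Under $P_b$, let $b'x=\sqrt{1-\sigma^2}\,\eta+\sigma Z$, with $\eta\sim\nu$ and $Z\sim N(0,1)$ independent, and let $x$ be independently standard Gaussian on $b^\perp$. The inner atoms define $F_b$ and the outer atoms define $Q_b$. The common covariance matrix is $I-(1-\sigma^2)bb'$, and (a) follows.

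Let $H_m$ be the orthonormal Hermite polynomials. The density of $P_b$ with respect to $N(0,I)$ is
\[
L_b(x)=\sum_{m\ge0}k_mH_m(b'x),\qquad k_m=(1-\sigma^2)^{m/2}\,\mathrm EH_m(\eta).
\]
Here $k_m=0$ for $1\le m\le2G+1$. Cram\'er's inequality $|H_m(t)|\le1.09e^{t^2/4}$ gives $|k_m|\le B(1-\sigma^2)^{m/2}$, for some $B=B(G,\eps)\ge2^G$. With inner products taken under $N(0,I)$ and $\rho=b'e$,
\[
\langle L_b-1,L_e-1\rangle=\chi(\rho):=\sum_{m\ge2G+2}k_m^2\rho^m.
\]
Thus $|\chi(\rho)|\le B^2p^2$ always, and $|\chi(\rho)|\le2B^2\rho^{2G+2}$ when $|\rho|\le1/2$.

For (b), let a query $\varphi$ have mean $t$ under $N(0,I)$ and mean $t_b$ under $P_b$. If $t$ is not a valid answer under $P_b$, then
\[
\|\varphi-t\|_{L^2}^2\le t(1-t)\le t_b(1-t_b)+|t_b-t|\le2n(t_b-t)^2.
\]
Let $\mathcal E$ be the set of such $b$ for which $t_b-t$ has a given sign, and suppose that it has uniform measure $\varrho>0$. Average $t_b-t=\langle\varphi-t,L_b-1\rangle$ over $\mathcal E$ and apply the Cauchy--Schwarz inequality. This shows that the average of $\chi(b'e)$ over $b,e\in\mathcal E$ is at least $1/(2n)$. Put $s=(8B^2n)^{-1/(2G+2)}\le1/2$. For fixed $b$, the set $\{e:|b'e|>s\}$ has measure at most $2e^{-ps^2/2}$. Therefore
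\[
\frac1{2n}\le\frac1{4n}+\frac{2B^2p^2e^{-ps^2/2}}{\varrho}.
\]
Counting both signs, the answer $t$ is invalid on a set of measure at most $16B^2np^2e^{-ps^2/2}$. Now fix the internal randomness of the algorithm, and answer every query by its mean under $N(0,I)$. Success requires these answers to be invalid for $P_b$ with probability at least $1/3$ over $b$ and that randomness. A union bound gives (b).

For (c), write $(1+\chi(\rho))^n=\sum_m\ell_m\rho^m$, with all $\ell_m\ge0$. Project the average over $b$ of $\prod_iL_b(x_i)$ onto the polynomials of degree at most $D$. By Hermite orthogonality, the projection has squared norm $\sum_{m\le D}\ell_m\mathrm E\rho^m$, where $\rho=b'e$ for independent uniform $b$ and $e$. We have $0\le\mathrm E\rho^m\le(D/p)^{m/2}$ for $m\le D$. The squared norm is therefore at most
\[
\{1+\chi(\sqrt{D/p})\}^n\le\exp\{2B^2n(D/p)^{G+1}\}.
\]
Remove the constant term and apply the Cauchy--Schwarz inequality.
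\end{proof}

\section{Applications}
\subsection{Illustrative Example}
Take $G=2$. Let $\nu$ put mass $25/51$ at each of $\pm\sqrt{4/5}$ and mass $1/102$ at each of $\pm\sqrt{11}$. Its odd moments vanish, its second moment is $(40+11)/51=1$, and its fourth moment is $(32+121)/51=3$. The corresponding $P_b$ has two equal clusters that barely overlap, and just under $2\%$ of outliers. Alone, the clusters would be revealed by their low kurtosis along $b$, and the outliers would be revealed by the high kurtosis they cause. Together, they first differ from $N(0,I)$ in the sixth moment. The proofs of Theorem~\ref{thm:lower}(b) and (c) apply, and the threshold for two clusters is $p^3$.

\subsection{Counting Gross Outliers}
A point drawn from a cluster has squared Mahalanobis distance close to $p$ from that cluster. Call a point a \emph{gross outlier} if its squared Mahalanobis distance from every component of $F$ is at least $2p$. Some lower bound on the mixing proportions is needed here, because a very small cluster cannot be told from a group of outliers.

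\begin{corollary}\label{cor:count}
Let $P=(1-\eps)F+\eps Q$, where $F$ has at most $G$ components, each with proportion at least $\pi_0$. There are $\eps_1,C_1>0$, depending only on $G$ and $\pi_0$, such that the following holds when $\eps\le\eps_1$ and $C_1p^{G+1}\le n\le e^{p/100}$. Compute $\hat F$ by Theorem~\ref{thm:upper} and keep its components of weight at least $\pi_0/(2G)$. Flag each observation whose squared Mahalanobis distance from every kept component exceeds $1.5p$. With probability at least $0.98$, every gross outlier is flagged and no observation from $F$ is flagged.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:upper}, we may assume that $\tv(\hat F,F)\le\kappa$, with $\kappa$ as small as we wish. Imagine running (F3) on data from $\hat F$. With positive probability, its conclusion holds for both $F$ and $\hat F$. Comparing the two partitions shows that each true component is within $C\kappa^c$ of a kept component, and that each kept component is within $C\kappa^c$ of a true one. By (F1), $\Delta\le0.01$ for all these pairs. A true squared distance $d^2$ then corresponds to a fitted one between $(d-0.01)_+^2/1.01$ and $(d+0.01)^2/0.99$. So every gross outlier is flagged, and no point with $d^2\le1.3p$ for some component is flagged. Finally, $n\Pr(\chi^2_p>1.3p)\le e^{p/100-0.018p}\le0.01$, because a large $C_1$ forces $p$ to be large.
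\end{proof}

If all the outliers are gross, their number is therefore found exactly. In Theorem~\ref{thm:lower}, a draw from $Q_b$ is a gross outlier except with probability $Ce^{-cp^2}$. A sample from $P_b$ has about $\eps n$ gross outliers, whereas a sample from $N(0,I)$ has none. So for $\pi_0\le c_0$, even deciding whether there are any gross outliers has threshold $p^{G+1}$ in the two models considered.

\section{Discussion}
It was shown that a Gaussian mixture can be fitted in polynomial time from $O(p^{G+1})$ observations containing an unknown, small, constant proportion of outliers, and that its gross outliers can then be identified. The lower bound has the same exponent, and it holds for clusters that are far apart and share a covariance matrix. Good separation therefore does not make the problem easier when the covariance matrices are unconstrained.

There are limitations. Theorem~\ref{thm:lower} concerns statistical queries and low-degree polynomials; it is the customary evidence of hardness, and not a proof about all polynomial-time algorithms. The constants in Theorem~\ref{thm:upper} depend heavily on $G$, and the algorithm is not proposed for practical use. Its error is a power of $\eps$, as in Bakshi et al.\ (2022), and we do not know whether an error close to $\eps$ is attainable at this sample size. Finally, the hard examples rely on one very small eigenvalue in an unknown direction. Parsimonious models that exclude this, such as mixtures of factor analyzers, may need far fewer observations.

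\appendix
\section{Mathematical Results}
\subsection{Proof of Lemma~\ref{lem:sample}}\label{app:sample}
Couple the data with independent draws $\tilde x_i$ from $F$. With probability at least $0.99$, they differ at no more than $2\eps n$ indices. Put $r=\lceil32/\eps^2\rceil$ and consider the sets $\{x:\sum_{j\le r}q_j(x)^2>t\}$, with $q_j\in\mathcal P$ and $t\in\R$. Membership of a given point is a quadratic inequality in $r\dim\mathcal P+1$ parameters. By the bound of Warren (1968) on sign patterns, the class has Vapnik--Chervonenkis dimension at most $Crp^{G+1}$. For a class of dimension $d$, the expected largest deviation of empirical from true probabilities is at most $C\sqrt{d/n}$ (Devroye and Lugosi, 2001, Ch.~3--4). So with probability at least $0.99$, all these deviations for the $\tilde x_i$ are at most $\eps^3$. Integrating over $t$, every sum $s$ of at most $r$ squares of elements of $\mathcal P$ satisfies
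\begin{equation}\label{eq:vc}
\Big|\frac1n\sum_i\min\{s(\tilde x_i),L\}-\E\min(s,L)\Big|\le L\eps^3\qquad\text{for all }L>0.
\end{equation}

For (a), let $s=\sum_kq_k^2$ be a sum of any number of squares, with $\E s=1$. Let $\tilde s$ be the average of $r$ independent copies of $(\sum_kZ_kq_k)^2$, where the $Z_k$ are independent standard Gaussian variables. For each $x$, $\tilde s(x)$ is distributed as $s(x)\chi_r^2/r$. Hence
\[
\mathrm E_Z\min\{\tilde s(x),L\}\ge\min\{s(x),L\}\,\mathrm E\min(1,\chi^2_r/r)\ge(1-\eps/4)\min\{s(x),L\}.
\]
Apply \eqref{eq:vc} to $\tilde s$ with $L=2/\eps$ and average over $Z$. This gives
\[
\frac1n\sum_i\min\{s(\tilde x_i),L\}\le\frac{1+2\eps^2}{1-\eps/4}\le1+\eps.
\]
In particular, $s(\tilde x_i)>L$ for at most $\eps n$ indices. Give weight zero to those indices and to those with $x_i\ne\tilde x_i$, and weight one to the rest. The resulting $w$ has $\delta(w)\le3\eps$ and $\hE_ws\le1+\eps$. The admissible $w$ and the admissible $s$ form compact convex sets, and $\hE_ws$ is bilinear. By the minimax theorem, a single $u$ works for every $s$.

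For (b), let $\E q^2=1$. Gaussian hypercontractivity gives $\E q^4\le9^{G+1}\sum_g\pi_g(\E_gq^2)^2\le C/a$. By \eqref{eq:vc}, for every $L>0$,
\[
\hE_wq^2\ge\E\min(q^2,L)-L(\eps^3+2\eps+\kappa)\ge1-\frac{C}{aL}-4L\kappa.
\]
Take $L=(a\kappa)^{-1/2}$.\qed

\subsection{Proof of Lemma~\ref{lem:white}}\label{app:white}
Put $\Lambda_0=Ca^{-2}$, with $C$ large. Start with all $w_i=1$, and write $H=\hE_wyy'$ for the current weights. Stop if
\[
\hE_w(v'y)^4\sos\Lambda_0(v'Hv)^2.
\]
Otherwise, because the cone of sums of squares is closed, there is a linear functional $\mathcal L$ on quartic forms that is nonnegative on squares and satisfies $\mathcal L\{\hE_w(v'y)^4\}>\Lambda_0\mathcal L\{(v'Hv)^2\}$. Find one by semidefinite programming, trim with scores $s_i=\mathcal L\{(v'y_i)^4\}$, and repeat.

While $\delta(w)\le6\eps$, Lemma~\ref{lem:sample}(b) gives $M\preceq2H$. Then \eqref{eq:sos} gives
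\[
\frac1n\sum_iu_iw_is_i\le\frac1n\sum_iu_is_i\le\frac{\Lambda_0}2\mathcal L\{(v'Hv)^2\}\le\frac1{2n}\sum_iw_is_i.
\]
By induction and Lemma~\ref{lem:trim} with $\kappa=1/2$, we have $\delta(w)\le6\eps$ throughout. At termination, Lemma~\ref{lem:sample} and the Cauchy--Schwarz inequality give
\[
(1-C\sqrt{\eps/a})\,v'Mv\le v'Hv\le(1+\eps)\,v'Mv+\sqrt{3\eps\Lambda_0}\;v'Hv.
\]
Choose affine coordinates with $\hE_wx=0$ and $\hE_wxx'=I$. In these coordinates $\|H-I\|\le6\eps$, and so $\|M-I\|\le C\sqrt\eps/a\le\eps^{1/3}$.\qed

\subsection{Proof of Lemma~\ref{lem:uni}}\label{app:uni}
Note that $h_m(t\alpha,t^2\beta)=t^mh_m(\alpha,\beta)$. We first show that $h_1=\dots=h_{2G}=0$ forces $\alpha=\beta=0$. By scaling, assume that all $|\beta_g|<1$. Let $f$ be the density of $\sum_g\pi_gN(\alpha_g,1+\beta_g)$ minus that of $N(0,1)$. Then $f$ is orthogonal to all polynomials of degree at most $2G$.

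A nontrivial linear combination of $G+1$ univariate Gaussian densities with distinct variances has at most $2G$ real zeros (Kalai et al., 2010). Sign changes survive a small perturbation of the variances, so $f$ has at most $2G$ sign changes. Some nonzero polynomial $q$ of degree at most $2G$ therefore has $qf\ge0$ everywhere. Since $\int qf=0$, we have $f=0$. Finite Gaussian mixtures are identifiable (Teicher, 1963), so $\alpha=\beta=0$.

Now put $\theta_0=\max_g\max(|\alpha_g|,|\beta_g|^{1/2})$. Let $\psi(a)$ be the minimum of $\max_{1\le m\le2G}|h_m|$ over all $(\pi,\alpha,\beta)$ with $\pi_g\ge a$, $\sum_g\pi_g=1$ and $\theta_0=1$. It is positive by compactness, and it is a semialgebraic function of $a$. Semialgebraic functions have at most polynomial growth (Bochnak et al., 1998, Section~2.6), so $\psi(a)\ge a^{C_0}$ for small $a$. Scaling gives $\max_{1\le m\le2G}|h_m|\ge a^{C_0}\min(1,\theta_0)^{2G}$ in general. The hypothesis then implies $\theta_0\le\theta$.\qed

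\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Arbas, J., Ashtiani, H. and Liaw, C. (2023). Polynomial time and private learning of unbounded Gaussian mixture models. \emph{ICML}.

Ashtiani, H., Ben-David, S., Harvey, N., Liaw, C., Mehrabian, A. and Plan, Y. (2020). Near-optimal sample complexity bounds for robust learning of Gaussian mixtures via compression schemes. \emph{J. ACM} 67(6).

Bakshi, A., Diakonikolas, I., Jia, H., Kane, D., Kothari, P. and Vempala, S. (2022). Robustly learning mixtures of $k$ arbitrary Gaussians. \emph{STOC}; arXiv:2012.02119.

Banfield, J. and Raftery, A. (1993). Model-based Gaussian and non-Gaussian clustering. \emph{Biometrics} 49.

Bochnak, J., Coste, M. and Roy, M.-F. (1998). \emph{Real Algebraic Geometry}. Springer.

Buhai, R.-D. and Steurer, D. (2023). Beyond parallel pancakes: quasi-polynomial time guarantees for non-spherical Gaussian mixtures. \emph{COLT}; arXiv:2112.05445.

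Clark, K. M. and McNicholas, P. D. (2019). Finding outliers in Gaussian model-based clustering. arXiv:1907.01136.

Depersin, J. and Lecu\'e, G. (2022). Robust sub-Gaussian estimation of a mean vector in nearly linear time. \emph{Ann. Statist.} 50.

Devroye, L. and Lugosi, G. (2001). \emph{Combinatorial Methods in Density Estimation}. Springer.

Diakonikolas, I., Hopkins, S., Pensia, A. and Tiegel, S. (2025). SoS certificates for sparse singular values and their applications. arXiv:2412.21203.

Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A. and Stewart, A. (2016). Robust estimators in high dimensions without the computational intractability. \emph{FOCS}.

Diakonikolas, I., Kane, D. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.

Dudeja, R. and Hsu, D. (2024). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann. Statist.} 52; arXiv:2204.07526.

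Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S. and Xiao, Y. (2017). Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM} 64(2).

Garc\'ia-Escudero, L., Gordaliza, A., Matr\'an, C. and Mayo-Iscar, A. (2008). A general trimming approach to robust cluster analysis. \emph{Ann. Statist.} 36.

Hopkins, S. and Li, J. (2018). Mixture models, robustness, and sum of squares proofs. \emph{STOC}.

Kalai, A., Moitra, A. and Valiant, G. (2010). Efficiently learning mixtures of two Gaussians. \emph{STOC}.

Kane, D. (2021). Robust learning of mixtures of Gaussians. \emph{SODA}; arXiv:2007.05912.

Kothari, P., Steinhardt, J. and Steurer, D. (2018). Robust moment estimation and improved clustering via sum of squares. \emph{STOC}.

Liu, A. and Moitra, A. (2021). Settling the robust learnability of mixtures of Gaussians. \emph{STOC}; arXiv:2011.03622.

Liu, A. and Moitra, A. (2022). Learning GMMs with nearly optimal robustness guarantees. \emph{COLT}; arXiv:2104.09665.

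Mao, C. and Wein, A. (2021). Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.

Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. \emph{FOCS}; arXiv:1004.4223.

Punzo, A. and McNicholas, P. D. (2016). Parsimonious mixtures of multivariate contaminated normal distributions. \emph{Biometrical J.} 58.

Rudelson, M. (1999). Random vectors in the isotropic position. \emph{J. Funct. Anal.} 164.

Teicher, H. (1963). Identifiability of finite mixtures. \emph{Ann. Math. Statist.} 34.

Warren, H. (1968). Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} 133.
\par\endgroup

\end{document}
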